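\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\loc}{{\rm loc}}
\newcommand{\res}{\,\llcorner\,}
\newcommand{\step}[1]{\par\vskip3pt\noindent{\it #1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Phase fields and integral Brakke flows in any codimension]{On a phase field approximation of the Steiner and Plateau problems in any codimension: existence, quantization, and asymptotic of gradient flows}
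\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a scalar phase field whose zero set is required to connect given points, or to span a given boundary. The energy is of Ambrosio--Tortorelli type, with an additional $p$-Dirichlet term whose exponent decreases to the codimension. We first prove that its gradient flow has global solutions. We then show that, in every dimension and every codimension $k\geq2$, critical points converge to stationary integral varifolds and gradient flows converge to integral Brakke flows. No minimality, stability, or convergence of the energy is assumed. The limiting flow may have junctions, and it satisfies the topological constraint at all times.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Steiner problem asks for a shortest connected set through finitely many points. The unoriented Plateau problem is its analogue for films spanning a boundary. In both problems the constraint is topological, and solutions have junctions. Bonnivard, Lemenant, and Santambrogio \cite{BLS} approximated the planar Steiner problem with a single scalar function $u$, by adding to the Ambrosio--Tortorelli energy a geodesic penalty which makes $u$ small along a connected set. For a variant of this functional, Bonnivard, Lemenant, and Millot \cite{BLM} proved existence, regularity, and convergence of minimizers. The method has since been adapted to curves in space \cite{BBL} and to films \cite{BBLM,Ma}. In a related direction, Maggi, Novack, and Restrepo \cite{MNR} impose a spanning condition on the level sets of an Allen--Cahn field.

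These convergence results concern minimizers. A computation, however, follows a descent, and the Steiner problem is NP-hard, so the descent cannot be expected to find the minimum. One would like to know that the phase field moves as the network or the film should, that it keeps the constraint, and that it can only come to rest at a true equilibrium. This calls for a theory of arbitrary critical points and of gradient flows.

Such a theory is available for some models without topological constraint. In codimension one, the Allen--Cahn equation produces stationary integral varifolds and integral Brakke flows \cite{HT,Il93,To}. In codimension two the same holds for the abelian Higgs model \cite{PS1,PPS}. The Ginzburg--Landau equation gives rectifiable limits \cite{AS,BOS}, which need not be integral \cite{PS2}. Junctions were reached very recently by Laux and Takasao \cite{LT}, who obtain rectifiable Brakke flows of codimension one from an Allen--Cahn system. In higher codimension there are results for smooth evolutions \cite{JS} and $\Gamma$-convergence results such as \cite{CFP}. We know of no diffuse model shown to converge to integral Brakke flows in codimension three or more. This article provides one, in the scalar setting of \cite{BLM}.
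\vskip3pt

Fix integers $d\geq1$ and $k\geq2$, and let $n:=d+k$. For $\eps\in(0,1/k)$ set
$$p:=\frac{k-\eps}{1-\eps}\in(k,k+1)\,,\qquad c:=\frac{\eps^{1-p}}{\sigma}\,,\qquad \sigma:=\HH^{k-1}(\mathbb S^{k-1})\,,$$
so that $p-k=\eps(p-1)$. For $u:\R^n\to[0,1]$ we consider
$$F_\eps(u):=\int_{\R^n}\Big(\eps|\nabla u|^2+\frac{(1-u)^2}{4\eps^k}+c\,|\nabla u|^p\Big)dx\,.$$
The last term gives positive capacity to sets of codimension $k$. Writing $b:=\eps$ and $v:=1/(4\eps^k)$, we put
\begin{equation}\label{dens}
e:=c|\nabla u|^p+b|\nabla u|^2+v(1-u)^2\,,\qquad a:=pc|\nabla u|^{p-2}+2b\,.
\end{equation}
Densities are identified with measures, so that $e(A)=\int_Ae\,dx$. The gradient flow of $F_\eps$ in the metric of $L^2(a\,dx)$ is the free boundary problem
\begin{equation}\label{flow}
a\,\partial_tu=\dv(a\nabla u)+2v(1-u)\quad\text{in }\{u>0\}\,,
\end{equation}
where the zero set moves by domain variations.

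Here is the precise meaning of \eqref{flow}. Let $\Omega$ be open and $u\in W^{1,p}_\loc(\Omega;[0,1])$. We call $(u,h)$ a {\sl critical pair} in $\Omega$ if $f:=ah^2\in L^1_\loc(\Omega)$ and
\begin{gather}
\int a\nabla u\cdot\nabla\big(\varphi\chi(u)\big)+\big(ah-2v(1-u)\big)\varphi\chi(u)=0\,,\label{out}\\
\int e\dv X-a\nabla u\cdot DX\nabla u=\int ah\,\nabla u\cdot X\,.\label{inn}
\end{gather}
Here $\varphi\in W^{1,p}\cap L^\infty$ and the $C^1$ vector field $X$ are arbitrary with compact support in $\Omega$, and $\chi$ is any Lipschitz function with $\chi(0)=0$. The case $h=0$ describes critical points of $F_\eps$ under variations which preserve the topology of the zero set.

A {\sl variational solution} of \eqref{flow} in $\Omega$ with initial datum $u_0$ is a function $u:\R^n\times[0,\infty)\to[0,1]$ with $u(0)=u_0$ and the following properties. For a.e.\ $t$, the pair $(u(t),\partial_tu(t))$ is critical in $\Omega$ and $F_\eps(u(t))\leq F_\eps(u_0)$. Moreover $\iint a|\partial_tu|^2\leq F_\eps(u_0)$, and
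\begin{equation}\label{locen}
\int\varphi(\cdot,0)\,e(u_0)+\iint e\,\partial_t\varphi-\varphi\, a|\partial_tu|^2-a\,\partial_tu\,\nabla u\cdot\nabla\varphi\ \geq0
\end{equation}
for all nonnegative $\varphi\in C^1_c(\Omega\times[0,\infty))$.

To describe the constraint, let $\Gamma\subset K_0$ be compact sets, with $K_0$ a Lipschitz image of a compact subset of $\R^d$. Let $\mathscr C$ be the family of smooth maps $\gamma:S\to\R^n\setminus\Gamma$, with $S$ a closed connected $k$-manifold, which cannot be homotoped off $K_0$ within $\R^n\setminus\Gamma$. In the spirit of \cite{HP}, a set is {\sl spanning} if it meets $\gamma(S)$ for every $\gamma\in\mathscr C$. We call $u$ spanning if, for every $\gamma\in\mathscr C$ and a.e.\ $(z,t)$ with $|z|<\dist(\gamma(S),\Gamma)$, the function $u(\gamma(\cdot)+z,t)$ vanishes somewhere on $S$. This function is continuous for a.e.\ $(z,t)$ because $p>k$. The condition replaces the geodesic penalty of \cite{BLM}. Finally, set
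$$u_0^\eps:=\min\big\{1,(\dist(\cdot,K_0)/\eps)^\eps\big\}\,.$$

\begin{theorem}\label{T1}
For every $\eps\in(0,1/k)$, there is a spanning variational solution of \eqref{flow} in $\R^n\setminus\Gamma$ with initial datum $u_0^\eps$.
\end{theorem}

Our main result identifies the limit. A family $(\mu_t)_{t\geq0}$ of Radon measures is an {\sl integral Brakke flow} in $\Omega$ if, for a.e.\ $t$, $\mu_t$ is the weight of an integral $d$-varifold with mean curvature $H\in L^2(\mu_t)$, and
\begin{equation}\label{brakke}
\int\varphi\,d\mu_t\,\Big|_{t_1}^{t_2}\leq\int_{t_1}^{t_2}\!\!\int\big(\partial_t\varphi-\varphi|H|^2+H\cdot\nabla\varphi\big)\,d\mu_t\,dt
\end{equation}
for all $0\leq t_1<t_2$ and all nonnegative $\varphi\in C^2_c(\Omega\times[0,\infty))$.

\begin{theorem}\label{T2}
Let $\eps_j\to0$, and let $u_j$ be variational solutions in $\Omega$ with $\sup_jF_{\eps_j}(u_j(0))<\infty$ and $e_j(0)\wto\mu_0$. Along a subsequence, $e_j(t)\wto\mu_t$ in $\Omega$ for a.e.\ $t$, where $(\mu_t)_{t\geq0}$ is an integral Brakke flow.

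For the solutions given by Theorem \ref{T1}, one has $\mu_0=\HH^d\res K_0$, and in addition:
\begin{enumerate}
\item[(i)] for every $t>0$, $\spt\mu_t$ is spanning and lies in the convex hull of $K_0$;
\item[(ii)] for some $t_i\to\infty$, $\mu_{t_i}$ converges to the weight of a stationary integral varifold in $\R^n\setminus\Gamma$ with spanning support;
\item[(iii)] if $d=1$, $\Gamma$ is finite, and $K_0$ is connected, then $\Gamma$ lies in one connected component of $\Gamma\cup\spt\mu_t$ for every $t>0$, and the same holds for the limit in {\rm (ii)}.
\end{enumerate}
\end{theorem}

The planar Steiner problem is included: view $\R^2$ as a plane in $\R^3$, and note that by (i) the flow stays in this plane. Theorem \ref{T2} rests on the following static result.

\begin{theorem}\label{T3}
Let $\eps_j\to0$, and let $(u_j,h_j)$ be critical pairs in $\Omega$ with $e_j+f_j$ bounded in $L^1_\loc(\Omega)$. Along a subsequence, $e_j\wto\mu$, where $\mu$ is the weight of an integral $d$-varifold with mean curvature $H\in L^2_\loc(\mu)$. Moreover,
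$$-a_jh_j\nabla u_j\wto H\mu\qquad\text{and}\qquad\int\varphi|H|^2d\mu\leq\liminf_j\int\varphi f_j$$
for all nonnegative $\varphi\in C_c(\Omega)$. In particular, the varifold is stationary if $h_j=0$.
\end{theorem}

Let us explain why the multiplicity is an integer. Near a flat sheet, $u$ behaves like $\dist^\eps$, so the energy is spread over all scales $\tau^{1/\eps}$ with $0<\tau<1$. Two sheets at such a distance would carry a fractional amount of energy, as Ginzburg--Landau vortices do. Here, however, parallel sheets attract each other, and the monotonicity formula detects this. A bundle with too much energy must therefore split at scales corresponding to $\tau$ close to $1$, and an induction concludes.

The limit $p\downarrow k$ is a scalar counterpart of the limit $p\uparrow2$ for circle valued maps studied by Stern \cite{St}. For Riesz capacities, Hausdorff measure is recovered by a similar limit in \cite{FL}. We construct the flow by elliptic regularization \cite{Il94,SeT}, and we pass to the limit in \eqref{locen} as in \cite{AS}. Brakke flows with junctions and fixed boundary have been constructed directly in \cite{SW,ST}. What is new here is their derivation from a phase field equation. We do not claim uniqueness of solutions to \eqref{flow}, and we do not treat the gradient flow of the penalized functional of \cite{BLM} itself.
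\vskip3pt

Section \ref{S2} contains the estimates on critical pairs. Theorem \ref{T1} is proved in Section \ref{S3}, Theorem \ref{T3} in Section \ref{S4}, and Theorem \ref{T2} in Section \ref{S5}.

\section{Estimates and compactness for critical pairs}\label{S2}

In this section and in Section \ref{S4}, we work in $\R^N$ with $D:=N-k\geq1$. We allow in \eqref{dens} any parameters
$$0\leq b\leq\eps\,,\qquad0\leq v\leq\eps^{-k}\,.$$
For $r\leq1$, the {\sl rescaling at $(x,r)$} of a critical pair is $(u(x+r\,\cdot),r^2h(x+r\,\cdot))$. It is critical for the parameters $r^{p-2}b$ and $r^pv$, and its densities are $r^pe(x+r\,\cdot)$ and $r^{p+2}f(x+r\,\cdot)$. We write $x=(x',x'')\in\R^D\times\R^k$, $\nabla=(\nabla',\nabla'')$, and $P:=\R^D\times\{0\}$. The index $j$ is dropped inside integrals when no confusion can arise.

\subsection{Monotonicity and limit measures}

With $\omega_D$ the volume of the unit ball of $\R^D$, set
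$$\Theta(x,r):=\frac{e(B_r(x))}{\omega_Dr^{N-p}}\,,\qquad\bar u(x,r):=\fint_{B_r(x)}u\,.$$
Note that $c\geq1/\sigma$. The Poincar\'e inequality gives
\begin{equation}\label{poinc}
\fint_{B_r(x)}|u-\bar u(x,r)|\leq C\big(\Theta(x,r)/c\big)^{1/p}\,.
\end{equation}
For $g\in W^{1,p}(B^k_1)$ and $0\leq\rho<1$, we also have
\begin{equation}\label{slice}
\Big|\fint_{B^k_1}g-\fint_{B^k_\rho}g\Big|\leq(1-\rho^\eps)^{1-1/p}\Big(c\int_{B^k_1}|\nabla g|^p\Big)^{1/p}\,,
\end{equation}
where the second mean is $g(0)$ if $\rho=0$. Indeed, $(k-1)/(p-1)=1-\eps$. By H\"older's inequality, the means of $g$ on the spheres of radii $s$ and $s\rho$ thus differ by at most $(\sigma^{-1}\int|\nabla g|^p)^{1/p}(\int_{s\rho}^st^{\eps-1}dt)^{1-1/p}$. It remains to average in $s$.

\begin{lemma}\label{mono}
For a critical pair in $B_r(x)$ and $0<s<r$, with $\partial_\nu$ the radial derivative,
\begin{multline*}
\Theta(x,r)-\Theta(x,s)\geq\frac1{\omega_D}\int_{B_r(x)\setminus B_s(x)}\frac{a|\partial_\nu u|^2}{|y-x|^{N-p}}\,dy\\-C\int_s^r\rho^{p-N}\big(f(B_\rho(x))\,e(B_\rho(x))\big)^{1/2}d\rho\,.
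\end{multline*}
\end{lemma}

\begin{proof}
Test \eqref{inn} with approximations of $(y-x)\mathbf 1_{B_\rho(x)}$. Since $a|\nabla u|^2\leq pe$, we get for a.e.\ $\rho$
$$(N-p)e(B_\rho)-\rho\int_{\partial B_\rho}\big(e-a|\partial_\nu u|^2\big)\leq\rho\big(p\,f(B_\rho)e(B_\rho)\big)^{1/2}\,.$$
Multiply by $\rho^{p-N-1}$ and integrate.
\end{proof}

We say that $x$ is {\sl $M$-good up to scale $r$} if $f(B_\rho(x))\leq Me(B_\rho(x))$ for all $\rho\leq r$. In that case $\exp(C\sqrt M\rho)\Theta(x,\rho)$ is nondecreasing on $(0,r]$. By the Besicovitch covering theorem, the points of a compact set $K$ which are not $M$-good have $e$-measure at most $CM^{-1}f(\{\dist(\cdot,K)\leq r\})$.

\begin{lemma}\label{limmeas}
Consider critical pairs with $p_j\to p_\infty\in[k,k+1)$. Let $\theta_j>0$ be such that $e_j/\theta_j\wto\mu$ and $f_j/\theta_j$ is bounded in $L^1_\loc$. Then the density
$$\vartheta(x):=\lim_{r\to0}\frac{\mu(B_r(x))}{\omega_Dr^{N-p_\infty}}$$
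exists and is finite $\mu$-a.e. If $p_\infty>k$, then $\vartheta=0$ $\mu$-a.e. If $p_\infty=k$, then $\mu\res\{\vartheta>0\}$ is $D$-rectifiable.
\end{lemma}

\begin{proof}
We may assume that $f_j/\theta_j\wto\nu$. For $\mu$-a.e.\ $x$, the ratio $\nu(B_\rho(x))/\mu(B_\rho(x))$ is bounded as $\rho\to0$. Passing to the limit in Lemma \ref{mono} shows that $\vartheta(x)$ exists and is finite. Now use the theorems of Marstrand and Preiss \cite[Chapters 14 and 17]{Mat}: if an $s$-density exists and is positive and finite on a set of positive measure, then $s$ is an integer and the measure is $s$-rectifiable on that set.
\end{proof}

\subsection{Flat sequences}

A {\sl flat sequence} is a sequence of critical pairs in balls $B_{R_j}$, with $R_j\to\infty$ and $\eps_j\to0$, together with numbers $\theta_j>0$, such that
$$e_j/\theta_j\wto\HH^D\res P\,,\quad f_j/\theta_j\wto0\,,\quad\theta_j\to\theta\in[0,\infty)\,,\quad u_j\to\lambda\ \text{ in }L^1_\loc\,,$$
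where $\lambda\in(0,1]$ is a constant. We call $\theta$ its {\sl density} and $\lambda$ its {\sl level}.

\begin{remark}\label{diag}
In Lemma \ref{limmeas}, suppose that $\eps_j\to0$, $\theta_j\to\theta$, and $u_j\to\lambda>0$ in $L^1_\loc$. At $\mu$-a.e.\ $x$ with $\vartheta(x)>0$, the measure $\mu$ has a tangent plane and $\nu(B_\rho(x))=O(\rho^D)$. Rescale at $(x,r_j)$, with $r_j\to0$ so slowly that, in particular, $r_j^{p_j-k}\to1$. After a rotation, this gives a flat sequence of density $\vartheta(x)\theta$ and level $\lambda$.
\end{remark}

\begin{lemma}\label{flat}
Every flat sequence has the following properties.
\begin{enumerate}
\item[(i)] The functions $a_j|\nabla'u_j|^2$, $a_j|\nabla u_j|^2-ke_j$, and $v_j(1-u_j)^2$ are $o(\theta_j)$ in $L^1_\loc$. Moreover $\theta_j^{-1}a_j\nabla u_j\otimes\nabla u_j\wto P^\perp\HH^D\res P$, where $P^\perp$ is the normal projection.
\item[(ii)] For $0<\delta<\lambda$, $\theta_j^{-1}e_j\mathbf 1_{\{u_j<\delta\}}\wto(\delta/\lambda)\HH^D\res P$.
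\item[(iii)] The functions $g_j(x'):=\int_{B^k_2}e_j(x',x'')\,dx''$ satisfy $g_j/\theta_j\to1$ in $L^1_\loc(\R^D)$.
\item[(iv)] $\theta\geq\lambda^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Test \eqref{inn} with $X=\varphi\,x_i\mathbf e_l$, where $i>D$. Since $x_i=0$ on $P$, we get $\int\varphi(e\,\delta_{il}-a\,\partial_iu\,\partial_lu)=o(\theta_j)$. Sum over $i=l>D$, and use the identity
$$ke-a|\nabla''u|^2=a|\nabla'u|^2+(k-2)b|\nabla u|^2+kv(1-u)^2-(p-k)c|\nabla u|^p\,.$$
The last term is $o(\theta_j)$ and the other three are nonnegative. All the claims follow.

(ii) Let $B$ be a ball and $m_j:=\fint_Bu_j$. For $s\in\{2,p_j\}$ one has $\|u_j-m_j\|_{L^s(B)}\leq C\|\nabla u_j\|_{L^{sN/(N+1)}(B)}$. Apply H\"older's inequality separately on a thin neighborhood of $P$ and on its complement. Since $e_j/\theta_j$ concentrates on $P$, we find
$$\int_Bb|u-m_j|^2+c|u-m_j|^p=o(\theta_j)\,,\qquad\text{and hence}\qquad\int_Ba|u-m_j|^2=o(\theta_j)\,.$$
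By (i), we also have $\int_Bv|u-m_j|^2\leq\int_Bv(1-u)^2=o(\theta_j)$. Now use \eqref{out} with $\varphi\in C^1_c(B)$ and
$$\chi(t)=\min\big\{t/\delta,\ (m_j-t)/(m_j-\delta)\big\}\,.$$
As $|\chi(t)|\leq C|t-m_j|$, the Cauchy--Schwarz inequality gives $\int\varphi\chi'(u)a|\nabla u|^2=o(\theta_j)$. By (i), this reads
$$\frac1\delta\int_{\{u<\delta\}}\varphi e=\frac1{\lambda-\delta}\int_{\{u\geq\delta\}}\varphi e+o(\theta_j)\,,$$
which is (ii).

(iii) We use Allard's strong constancy lemma \cite[1.(4)]{Al86} (see also \cite[Lemma 4.3]{DDG}): nonnegative functions which are bounded in $L^1_\loc$, and whose gradients have the form $\dv X_j+Y_j$ with $X_j,Y_j\to0$ in $L^1_\loc$, are relatively compact in $L^1_\loc$. Let $\psi\in C^1_c(B_2^k;[0,1])$ equal $1$ near $0$. Test \eqref{inn} with $\varphi(x')\psi(x'')\mathbf e_i$ for $i\leq D$. By (i), the lemma applies to $\theta_j^{-1}\int\psi e_j\,dx''$. This function converges weakly to $1$, and it differs from $g_j/\theta_j$ by $o(1)$ in $L^1_\loc$.

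(iv) Fix $\delta\in(0,\lambda)$. By (ii) and (iii), the set of $x'\in B^D_1$ for which $u_j(x',\cdot)$ takes a value below $\delta$ in $B_1^k$ has measure bounded away from zero. We can choose such an $x'$ with $g_j(x')=(1+o(1))\theta_j$ and $\int_{B_2^k}|u_j(x',\cdot)-\lambda|=o(1)$. Apply \eqref{slice} with $\rho=0$, on the unit ball centered at a point where $u_j(x',\cdot)<\delta$. This gives $(\lambda-\delta)^k\leq\theta$. Let $\delta\to0$.
\end{proof}

\subsection{Lower density and strong compactness}

The exponent $N-p$ in Lemma \ref{mono} is smaller than $D$, so the usual proof of a lower density bound is not available. The next lemma replaces it.

\begin{lemma}\label{low}
Consider critical pairs in $\Omega$ with $e_j+f_j$ bounded in $L^1_\loc$. Assume that $\eps_j$ is constant or tends to $0$. Let $K\subset\Omega$ be compact, $\ell>0$, $r_j\to0$, and $\beta_j\to0$. Then
$$e_j\big(\{x\in K:\ \Theta_j(x,r_j)\leq\beta_j\,,\ u_j(x)\leq\bar u_j(x,r_j)-\ell\}\big)\to0\,.$$
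\end{lemma}

\begin{proof}
Suppose not. For a subsequence and a large fixed $M$, the set in the statement contains a set $G$ with $e_j(G)\geq c_0>0$, made of Lebesgue points of $u_j$ which are $M$-good up to scale $r_j$. We drop the index $j$ and put $s_i:=2^{-i}r$.

\step{Step 1 (choice of a ball).} For $x\in G$, let $i(x)$ be the first index such that $\bar u(x,s_i)<\bar u(x,r)-\ell/2$. By \eqref{poinc} and $\beta\to0$,
$$\ell\leq C\sum_{1\leq i<i(x)}\Theta(x,s_i)^{1/p}\,.$$
Let $Y_i$ be a maximal $s_i/4$-separated subset of $G^i:=\{x\in G:i<i(x)\}$, and set
$$Z_i:=\sum_{y\in Y_i}e(B_{s_i}(y))\,\Theta(y,s_i)^{1/p}\,.$$
Since $G^{i+1}\subset G^i$, we have $\int_{G^{i+1}}\Theta(x,s_{i+1})^{1/p}de\leq CZ_i$. Hence $\sum_iZ_i\geq c_1>0$. On the other hand, monotonicity and bounded overlap give $Z_i\leq C\beta^{1/p}$.

Choose integers $L=L_j\to\infty$ with $L\beta^{1/p}\to0$. If $Z_{i+L}\leq Z_i/2$ held for all $i$, then $\sum_iZ_i\leq CL\beta^{1/p}$, which is impossible. So $Z_{i+L}>Z_i/2$ for some $i$. Each point of $Y_{i+L}$ is within $s_i/4$ of $Y_i$. Thus there is $y\in Y_i$ with
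\begin{equation}\label{select}
\sum_{z\in Y_{i+L}\cap\overline B_{s_i/4}(y)}e(B_{s_{i+L}}(z))\,\Theta(z,s_{i+L})^{1/p}>\frac12\,e(B_{s_i}(y))\,\Theta(y,s_i)^{1/p}\,.
\end{equation}

\step{Step 2 (blow-up).} Put $\theta_j:=\Theta(y,s_i)\in(0,2\beta_j]$. For the points $z$ in \eqref{select}, monotonicity gives $\Theta(z,s_{i+L})\leq2\Theta(z,s_i/2)\leq C\theta_j$, and the balls $B_{s_{i+L}}(z)$ have bounded overlap. Hence there is $c_2>0$ such that the balls with $\Theta(z,s_{i+L})\geq c_2\theta_j$ carry at least a fraction $c_2$ of $e(B_{s_i}(y))$. Their centers satisfy $\Theta(z,\rho)\geq c_2\theta_j/2$ for $s_{i+L}\leq\rho\leq s_i/2$.

Rescale at $(y,s_i)$. On $B_1$, a subsequence satisfies $e_j/\theta_j\wto\mu$, and $f_j/\theta_j\to0$ because $y$ is good and $s_i\to0$. The selected centers converge in the Hausdorff sense to a set of positive $\mu$-measure, on which the lower density of $\mu$ is positive. If $\eps_j$ is constant, this contradicts Lemma \ref{limmeas}.

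Suppose that $\eps_j\to0$. Since $y\in G^i$, we have $\bar u(y,s_i)\geq\ell/2$. By \eqref{poinc}, a subsequence of the rescaled functions converges in $L^1(B_1)$ to a constant $\lambda\geq\ell/2$. Remark \ref{diag} then produces a flat sequence of density $0$ and level $\lambda$, in contradiction with Lemma \ref{flat}(iv).
\end{proof}

\begin{corollary}\label{lowcor}
Under the same assumptions, let $e_j\wto\mu$. Then
$$\limsup_{r\to0}\limsup_{j\to\infty}\,e_j\big(\{x\in K:u_j(x)\leq\bar u_j(x,r)-\ell\}\big)\leq\mu(K\cap\{\vartheta>0\})\,.$$
\end{corollary}

\begin{proof}
Split the set according to whether $\Theta_j(x,r)\leq\beta$ or not. By Lemma \ref{low} and a diagonal argument, the first part is negligible as $j\to\infty$, $r\to0$, and $\beta\to0$ in this order. For the second part, the upper limit in $j$ is at most the $\mu$-measure of the compact set $\{x\in K:\mu(\overline B_r(x))\geq\beta\omega_Dr^{N-p_\infty}\}$. The upper limit of this quantity as $r\to0$ is at most $\mu(K\cap\{\vartheta\geq\beta\})$.
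\end{proof}

As for stationary $p$-harmonic maps \cite{TW}, the fact that $p$ is not an integer yields compactness.

\begin{proposition}\label{compact}
Fix $\eps$, $b$, and $v$. Let $(u_j,h_j)$ be critical pairs with $e_j+f_j$ bounded in $L^1_\loc$ and $u_j\to u$ in $L^1_\loc$. Then $u_j\to u$ strongly in $W^{1,p}_\loc$.
\end{proposition}

\begin{proof}
We may assume that $e_j$ converges weakly. Let $\varphi\geq0$ be a cutoff function and $u^r:=\bar u(\cdot,r)$. Since $\bar u_j(\cdot,r)\to u^r$ locally uniformly, Lemma \ref{limmeas} and Corollary \ref{lowcor} give
\begin{equation}\label{onesided}
\lim_{r\to0}\limsup_{j\to\infty}\int\varphi\,(u^r-u_j)_+\,de_j=0\,.
\end{equation}
Take $\chi(t):=\min\{t/\delta,1\}$. Testing \eqref{out} with $\varphi$ gives $\int_{\{u_j<\delta\}}\varphi a_j|\nabla u_j|^2\leq C\delta$. Testing it with $\varphi(u_j-u^r)$ gives
$$\int\varphi\chi(u_j)a_j\nabla u_j\cdot\nabla(u_j-u^r)\leq\frac p\delta\int\varphi(u^r-u_j)_+de_j+C\|u_j-u^r\|_{L^p(\spt\varphi)}\,.$$
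Let $j\to\infty$ and then $r\to0$. By \eqref{onesided} and the first estimate,
$$\limsup_j\int\varphi\,a_j\nabla u_j\cdot\nabla(u_j-u)\leq C\sqrt\delta\,.$$
Let $\delta\to0$. The uniform monotonicity of $\xi\mapsto|\xi|^{p-2}\xi$ concludes the proof.
\end{proof}

\section{Existence of spanning gradient flows}\label{S3}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $\eps$. Write $\Omega:=\R^n\setminus\Gamma$, $u_0:=u_0^\eps$, and $F_0:=F_\eps(u_0)$. This energy is finite, by the computation in Subsection \ref{S52}.

\step{Step 1 (elliptic regularization).} Consider the smooth maps $\Psi:S\times B\to\Omega\times(0,\infty)$, with $B\subset\R^{n+1}$ a ball, such that each $\Psi(s,\cdot)$ is a local diffeomorphism and the spatial component of each $\Psi(\cdot,z)$ belongs to $\mathscr C$. Let $\mathscr A$ be the set of functions $u\in W^{1,p}_\loc(\R^n\times[0,\infty);[0,1])$ with trace $u_0$ such that, for each such $\Psi$, the function $u\circ\Psi(\cdot,z)$ has a zero for a.e.\ $z$.

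The function $u_0$, extended constantly in time, belongs to $\mathscr A$. Every element of $\mathscr A$ is spanning, as we see by taking $\Psi(s,(z,t))=(\gamma(s)+z,t)$. The set $\mathscr A$ is closed under weak convergence in $W^{1,p}_\loc$. Indeed, by Fatou's lemma, for a.e.\ $z$ a subsequence of the slices is bounded in $W^{1,p}(S)$ and converges in $L^p(S)$. It then converges uniformly, since $p>k$. Finally, $\mathscr A$ is invariant under flows of vector fields with compact support in $\Omega\times(0,\infty)$, under compactly supported reparametrizations of time, and under $u\mapsto u+s\varphi\chi(u)$ followed by truncation to $[0,1]$.

For $\eta\in(0,1)$, define $e^\eta$ and $a^\eta$ by \eqref{dens} with $\nabla$ replaced by $\nabla_\eta:=(\nabla,\sqrt\eta\,\partial_t)$. By the direct method,
$$I_\eta(u):=\frac1\eta\int_0^\infty\!\!\int_{\R^n}\exp(-t/\eta)\,e^\eta\,dx\,dt$$
has a minimizer $u_\eta$ in $\mathscr A$, and $I_\eta(u_\eta)\leq F_0$. We perform the above variations, with test functions multiplied by $\exp(t/\eta)$. Truncation does not increase $I_\eta$, so $u=u_\eta$ satisfies
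\begin{gather}
\iint a^\eta\nabla_\eta u\cdot\nabla_\eta(\varphi\chi(u))+\big(a^\eta\partial_tu-2v(1-u)\big)\varphi\chi(u)=0\,,\label{w1}\\
\iint e^\eta\dv X-a^\eta\nabla u\cdot DX\nabla u-a^\eta\partial_tu\,\nabla u\cdot(X+\eta\,\partial_tX)=0\,,\label{w2}\\
\iint\big(e^\eta-\eta a^\eta|\partial_tu|^2\big)\partial_t\xi-a^\eta\partial_tu\,\nabla u\cdot\nabla\xi-a^\eta|\partial_tu|^2\xi=0\,.\label{w3}
\end{gather}
Here $\varphi$, $X$, and $\xi$ have compact support in $\Omega\times(0,\infty)$. In \eqref{w3}, $\xi\in C_c^\infty(0,\infty)$ may also depend on $t$ only.

\step{Step 2 (energy bounds).} Put $E(t):=\int e^\eta dx$, $Q(t):=\int a^\eta|\partial_tu_\eta|^2dx$, and $\mathcal E:=E-\eta Q$. By \eqref{w3}, $\mathcal E'=-Q$. Hence $(\exp(-t/\eta)\mathcal E)'=-\eta^{-1}\exp(-t/\eta)E$. Since $|\mathcal E|\leq CE$, we can integrate from $t$ to $\infty$. We find $\mathcal E\geq0$ and $\mathcal E(0+)=I_\eta(u_\eta)$. Therefore
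\begin{equation}\label{wb}
\int_0^\infty Q\,dt\leq F_0\,,\qquad E\leq F_0+\eta Q\,.
\end{equation}
As $a^\eta\geq2\eps$, $\partial_tu_\eta$ is bounded in $L^2$. Along a sequence $\eta\to0$, we thus have $u_\eta\to u$ in $L^2_\loc(\R^n)$, locally uniformly in time. Moreover $\nabla u_\eta\wto\nabla u$ in $L^p_\loc$, $\partial_tu_\eta\wto\partial_tu$ in $L^2$, and $\sqrt\eta\,\partial_tu_\eta\to0$ in $L^p$. The limit $u$ is spanning, by the closure argument of Step 1, and $F_\eps(u(t))\leq F_0$ for a.e.\ $t$.

\step{Step 3 (strong convergence).} For $t>\sqrt\eta$, set $U_{\eta,t}(x,z):=u_\eta(x,t+\sqrt\eta z)$. By \eqref{w1}--\eqref{w3}, this function and $h:=\partial_tu_\eta(x,t+\sqrt\eta z)$ form a critical pair in $\Omega\times(-1,1)\subset\R^{n+1}$. By \eqref{wb}, its energy is at most $3F_0$, and $q_\eta(t):=\int f$ satisfies $\int q_\eta\,dt\leq2F_0$. For $K\subset\Omega$ compact, set
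$$\delta_\eta(t):=\int_{K\times(-1/2,1/2)}|\nabla_xU_{\eta,t}-\nabla u(\cdot,t)|^p\,.$$
Proposition \ref{compact}, with $N=n+1$, shows that $\delta_\eta(t)\to0$ along any subsequence for which $q_\eta(t)$ is bounded. Hence $\delta_\eta\to0$ locally in measure. Being uniformly bounded, it tends to $0$ in $L^1_\loc$. By continuity of translations in $L^p$, we conclude that $\nabla u_\eta\to\nabla u$ in $L^p_\loc(\Omega\times(0,\infty))$.

\step{Step 4 (conclusion).} Now $(a^\eta)^{1/2}$ and $(a^\eta)^{1/2}\nabla u_\eta$ converge strongly in $L^2_\loc$, and $(a^\eta)^{1/2}\partial_tu_\eta\wto a^{1/2}\partial_tu$. We can pass to the limit in \eqref{w2}, and in \eqref{w1} when $\chi\in C^1$. Using countable dense families of test functions and then approximation, we see that $(u(t),\partial_tu(t))$ is critical for a.e.\ $t$.

Lower semicontinuity gives $\iint a|\partial_tu|^2\leq F_0$. In \eqref{w3}, it gives \eqref{locen} for test functions vanishing near $t=0$. Finally, $u(t)\to u_0$ in $L^2$ as $t\to0$ and $F_\eps(u(t))\leq F_0$. Lower semicontinuity on open sets then forces $e(u(t))\wto e(u_0)$, and \eqref{locen} follows in general.
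\end{proof}

\section{Quantization of the energy}\label{S4}

\subsection{The logarithmic profile}

By a theorem of Iwaniec and Sbordone \cite{IS}, there is $q\in(k-1,k)$ such that every distributional solution $w\in W^{1,q}_\loc$ of $\dv(|\nabla w|^{k-2}\nabla w)=0$ in an open subset of $\R^k$ belongs to $W^{1,k}_\loc$. We fix such a $q$.

\begin{lemma}\label{profile}
Consider a flat sequence of density $\theta$ and level $\lambda$, and put $w_j:=(u_j-\bar u_j(0,1))/\eps_j$. Assume that $v_j\to0$, that $a_jh_j\to0$ and $\nabla'w_j\to0$ in $L^1_\loc$, and that for some $A$,
\begin{equation}\label{growth}
\limsup_j\int_{-L}^L\fint_{B_{\exp s}}\big(\exp(s)|\nabla w_j|\big)^q\,dx\,ds\leq AL\qquad\text{for all }L\geq1\,.
\end{equation}
Then $\nabla w_j\to\kappa\,x''/|x''|^2$ in $L^1_\loc$, where $\kappa:=(\theta/\lambda)^{1/(k-1)}$.
\end{lemma}

\begin{proof}
Along a subsequence, $w_j\wto w$ in $W^{1,q}_\loc$, where $w$ depends only on $x''$, and $\nabla w_j$ generates a Young measure $(\pi_x)$. Write $A_j(\xi):=|\xi|^{p_j-2}\xi$ and $\chi(t):=\min\{2t/\lambda,1\}$. Dividing \eqref{out} by $p_j$ gives
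\begin{equation}\label{eqw}
\int\chi(u_j)\Big(\frac1\sigma A_j(\nabla w_j)+\frac{2b_j\eps_j}{p_j}\nabla w_j\Big)\cdot\nabla\varphi=-\int\varphi Z_j\,,
\end{equation}
where $p_jZ_j=\chi'(u_j)a_j|\nabla u_j|^2+\chi(u_j)(a_jh_j-2v_j(1-u_j))$. By Lemma \ref{flat}(i) and (ii), $Z_j\wto(\theta/\lambda)\HH^D\res P$, and $Z_j\to0$ in $L^1_\loc(\R^N\setminus P)$. Also, $\chi(u_j)\to1$ in measure, and $A_j(\nabla w_j)$ is locally equi-integrable because $k-1<q$.

\step{Step 1 (convergence of gradients).} We use the div-curl argument of \cite{DHM}. Let $l$ be affine, let $T_s$ be the truncation at $\pm s$, and let $\varphi\geq0$ have compact support outside $P$. Test \eqref{eqw} with $\varphi T_s(w_j-l)$, and subtract the identity $\sigma^{-1}\int A_j(\nabla l)\cdot\nabla(\varphi T_s(w_j-l))=0$. The term containing $b_j$ is at least $-o(1)$. Since $(A_j(\xi)-A_j(\xi'))\cdot(\xi-\xi')\geq c_0\min\{|\xi-\xi'|^{k+1},1\}$, we obtain
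$$\int_{\{|w-l|<s\}}\varphi\,\big\langle\pi_x,\min\{|\xi-\nabla l|^{k+1},1\}\big\rangle\leq Cs\int|\nabla\varphi|\big(\langle\pi_x,|\xi|^{k-1}\rangle+|\nabla l|^{k-1}\big)\,.$$
For a.e.\ $x_0$, take for $l$ the approximate tangent of $w$ at $x_0$, for $\varphi$ a standard cutoff function of $B_r(x_0)$, and $s=\alpha r$. Divide by $r^N$, let $r\to0$, and then let $\alpha\to0$. We find $\pi_{x_0}=\delta_{\nabla w(x_0)}$. Thus $\nabla w_j\to\nabla w$ in measure, and so in $L^1_\loc$. By \eqref{eqw},
\begin{equation}\label{klap}
\dv(|\nabla w|^{k-2}\nabla w)=\sigma\kappa^{k-1}\delta_0\quad\text{in }\R^k\,.
\end{equation}

\step{Step 2 (identification).} By the choice of $q$, $w$ is $k$-harmonic in $\R^k\setminus\{0\}$. By \eqref{growth} and the Poincar\'e inequality, $\fint_{B_R}|w|\leq C(1+|\log R|)$. Local boundedness of $k$-harmonic functions then gives $|w|\leq C(1+|\log|x''||)$.

Such a function is affine in $\log|x''|$, see \cite{KV}. We recall the argument. By comparison with radial solutions, the maximum $M(t)$ of $w$ on $\{|x''|=\exp t\}$ is convex in $t$, and the minimum $m(t)$ is concave. The growth bound makes $M$ Lipschitz. Harnack's inequality, applied to $\max_{[t-1,t+1]}M-w$, shows that $M-m$ is bounded. Being convex, $M-m$ is constant, so $M$ is affine. The strong comparison principle with a radial solution gives $w=M(\log|x''|)$. By \eqref{klap}, the slope is $\kappa$.
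\end{proof}

\subsection{Integrality for flat sequences}

\begin{proposition}\label{quant}
For every flat sequence, the ratio $m:=\theta/\lambda^k$ is a positive integer.
\end{proposition}

\begin{proof}
By Lemma \ref{flat}(iv), all ratios are at least $1$. Suppose that some ratio is not an integer, and let $m_*$ be the infimum of such ratios. Fix a flat sequence with $m\notin\N$ and $m<m_*+1/2$. Note that $m>1$. Let $\delta>0$ be small. The constants $C$ below may depend on the sequence, but not on $\delta$. We write
$$\rho_j(\tau):=\tau^{1/\eps_j}\,,\qquad\text{so that}\quad\rho_j(\tau)^{p_j-k}=\tau^{p_j-1}\,.$$

\step{Step 1 (good points).} Put $n_j(x'):=\int_{B^k_2}|u_j(x',\cdot)-\lambda|$. By Lemma \ref{flat}, there are $\alpha_j\to0$ such that
$$\int_{B_4}\big(f_j+a_j|\nabla'u_j|^2\big)\leq\alpha_j^{k+1}\,,\qquad\int_{B^D_3}\big(|g_j-\theta|+n_j\big)\leq\alpha_j^2\,.$$
Let $G_j$ be the set of $x\in Q:=B_1^D\times B_1^k$ such that, for all $\rho\leq1$,
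$$\int_{B_\rho(x)}\big(f_j+a_j|\nabla'u_j|^2\big)\leq\alpha_je_j(B_\rho(x))\,,\qquad\fint_{B^D_\rho(x')}\big(|g_j-\theta|+n_j\big)\leq\alpha_j\,.$$
The Besicovitch theorem, the maximal inequality, and the equi-integrability of $g_j$ give $e_j(Q\setminus G_j)\to0$. Uniformly for $x\in G_j$, $\tau\in[1/2,1]$, and $\rho=\rho_j(\tau)$, we have
\begin{gather}
e_j\big(B^D_\rho(x')\times B^k_2\big)=(\theta+o(1))\omega_D\rho^D\,,\qquad\Theta_j(x,\rho)\leq\theta\tau^{k-1}+o(1)\,,\label{cyl}\\
|\bar u_j(x,\rho)-\lambda|\leq C\sqrt{1-\tau}+o(1)\,.\label{lev}
\end{gather}
The relations \eqref{cyl} are immediate. For \eqref{lev}, apply \eqref{slice} on each slice above $B_\rho^D(x')$ and average. This gives the bound for the mean of $u_j$ on $B^D_\rho(x')\times B^k_\rho(x'')$. By the Poincar\'e inequality, that mean differs from $\bar u_j(x,\rho)$ by $O(c_j^{-1/p_j})=o(1)$.

We shall use twice the following observation.
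\begin{itemize}
\item[$(*)$] Let $x_j\in G_j$ and $\rho_j\to0$. Assume that $\Theta_j(x_j,R\rho_j)\to\Theta>0$ for every $R>0$, and that $\bar u_j(x_j,\rho_j)\to U>0$. Then the rescalings at $(x_j,\rho_j)$ form a flat sequence of density $\Theta$ and level $U$.
\end{itemize}
Indeed, $f_j$ and $a_j|\nabla'u_j|^2$ vanish in the limit after rescaling. By \eqref{inn}, any limit of the rescaled energies is invariant along $P$, say $\HH^D\otimes\varsigma$. Its mass ratio $\int(1-|x''|^2/R^2)_+^{D/2}d\varsigma$ equals $\Theta$ for all $R$, so $\varsigma=\Theta\delta_0$. The convergence to $U$ follows from \eqref{poinc}.

\step{Step 2 (choice of a scale and a cylinder).} Let $\zeta_j:=|\nabla u_j|+|\nabla'u_j|/\alpha_j$, so that $c_j\int_{B_4}\zeta_j^{p_j}\leq C$. Define
$$J_j(x,\tau):=\fint_{B_\rho(x)}(\rho\zeta_j/\eps_j)^q\,,\qquad\rho=\rho_j(\tau)\,.$$
By the definition of $G_j$, every ball of radius $\rho\leq1$ satisfies $e_j(G_j\cap B_\rho)\leq C\rho^D$. Since $d\tau/\tau=\eps\,d\rho/\rho$ and $\rho^{-k}\leq\rho^{-p}$, Fubini's theorem gives
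\begin{equation}\label{Jb}
\int_{G_j}\int_{1/2}^1J_j\,d\tau\,de_j\leq C+C\eps\int_{B_4}\int_{\eps/\zeta}^\infty\rho^{-p}\Big(\frac{\rho\zeta}\eps\Big)^q\frac{d\rho}\rho\,dy\leq C+Cc\int_{B_4}\zeta^p\leq C\,.
\end{equation}

Choose $R_j\to\infty$ with $R_j^{\eps_j}\to1$. For $x\in G_j$, the function $\tau\mapsto\Theta_j(x,\rho_j(\tau))$ is bounded, and it is nondecreasing up to a factor $1+o(1)$. Averaging in $\tau$, we find $\tau_j\in[1-2\delta,1-\delta]$ such that $\rho_j:=\rho_j(\tau_j)$ satisfies
$$\int_{G_j}\big|\Theta_j(x,R_j\rho_j)-\Theta_j(x,\rho_j/R_j)\big|\,de_j\to0\,.$$
We may assume that $\tau_j\to\tau_*$. By \eqref{lev}, $\bar u_j(\cdot,\rho_j)\geq3\lambda/4$ on $G_j$. Lemma \ref{low}, with $\ell=\lambda/4$, then provides $\beta>0$ such that
$$\limsup_je_j\big(\{x\in G_j:u_j(x)<\lambda/2\,,\ \Theta_j(x,\rho_j)\leq\beta\}\big)\leq\delta^2\,.$$
Together with \eqref{Jb} and Lemma \ref{flat}(ii), this gives sets $H_j\subset G_j\cap\{u_j<\lambda/2\}$ with $e_j(H_j)\geq(\theta/2-C\delta^2)\omega_D$, on which, uniformly,
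\begin{equation}\label{typ}
\Theta_j(x,\rho_j)\geq\beta\,,\qquad\Theta_j(x,R_j\rho_j)-\Theta_j(x,\rho_j/R_j)\to0\,,\qquad\int_{1/2}^1J_j(x,\tau)\,d\tau\leq\delta^{-2}\,.
\end{equation}
Averaging over the centers, we find cylinders $C_j=B^D_{\rho_j}(x_j')\times\R^k$ such that
\begin{equation}\label{heavy}
e_j(H_j\cap C_j)\geq(\theta/2-C\delta^2)\,\omega_D\rho_j^D\,.
\end{equation}

\step{Step 3 (the cylinder contains a single sheet).} Choose $x_j^1\in H_j\cap C_j$. Suppose that $x^1_j,\dots,x_j^i$ have been chosen. If $H_j\cap C_j$ contains points whose distance to these is not $O(\rho_j)$, pass to a subsequence and choose $x_j^{i+1}\in H_j\cap C_j$ at distance $\gg\rho_j$ from them.

By \eqref{typ}, monotonicity, and $(*)$, a subsequence of the rescalings at $(x^i_j,\rho_j)$ is flat. Call $\Theta_i\geq\beta$ its density and $U_i$ its level. By \eqref{lev}, $U_i=\lambda+O(\sqrt\delta)$. Put $M_i:=\Theta_i\tau_*^{1-k}$. The sets $B^D_{\rho_j}((x^1_j)')\times B^k_{\rho_j}((x^i_j)'')$ are eventually disjoint, and they carry energy $(M_i+o(1))\omega_D\rho_j^D$. So \eqref{cyl} gives $\sum_iM_i\leq\theta$, and the selection stops after finitely many steps, say $I$.

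At that point $H_j\cap C_j$ is covered by the balls $B_{R\rho_j}(x_j^i)$, for a fixed $R$. Apply Lemma \ref{flat}(ii) to each of the $I$ flat sequences and use \eqref{heavy}. We obtain
\begin{equation}\label{sums}
\sum_{i=1}^IM_i\leq\theta\,,\qquad\sum_{i=1}^I\frac{\lambda M_i}{U_i}\geq\theta-C\delta^2\,.
\end{equation}
Hence the ratios $m_i:=\Theta_i/U_i^k\geq1$ satisfy $\sum_im_i=m+O(\sqrt\delta)$. If $I\geq2$, then $m_i\leq m-1+C\sqrt\delta<m_*$, so every $m_i$ is an integer. This gives $\dist(m,\N)\leq C\sqrt\delta$, which is false for small $\delta$. Thus $I=1$, and \eqref{sums} yields
\begin{equation}\label{single}
\Theta_1\geq(\theta-C\delta^2)\,\tau_*^{k-1}U_1/\lambda\,.
\end{equation}

\step{Step 4 (evolution across scales).} Set $x_j:=x_j^1$. Write $\Theta^j(\tau):=\Theta_j(x_j,\rho_j(\tau))$, $U^j(\tau):=\bar u_j(x_j,\rho_j(\tau))$, and $J^j(\tau):=J_j(x_j,\tau)$. Let $w_{j,\tau}$ be the function associated in Lemma \ref{profile} with the rescaling at $(x_j,\rho_j(\tau))$. Then
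\begin{equation}\label{Uder}
\tau(U^j)'(\tau)=\fint_{B_1}y\cdot\nabla w_{j,\tau}\,dy\,,
\end{equation}
so $(U^j)'$ is bounded in $L^q(1/2,1)$ by \eqref{typ}. Along a subsequence, $U^j\to U$ uniformly, and $\Theta^j\to\Theta$ pointwise by Helly's theorem, with $\Theta$ nondecreasing. By \eqref{cyl} and \eqref{lev},
\begin{equation}\label{ends}
U(\tau_*)=U_1\,,\qquad U(1)=\lambda\,,\qquad\Theta_1\leq\Theta(\tau)\leq\theta\tau^{k-1}\quad\text{for }\tau_*<\tau<1\,.
\end{equation}

Let $\tau\in(\tau_*,1)$ be a continuity point of $\Theta$. By $(*)$, the rescalings at $(x_j,\rho_j(\tau))$ are flat, with density $\Theta(\tau)$ and level $U(\tau)$. We check the hypotheses of Lemma \ref{profile}. The radius $\rho=\rho_j(\tau)$ is exponentially small in $1/\eps_j$. After rescaling, $v_j\leq\eps_j^{-k}\rho^{p_j}\to0$ and
$$\int_{B_R}a|h|\leq\Big(f(B_R)\int_{B_R}a\Big)^{1/2}\leq C_R(\rho^2c_j)^{1/2}\to0\,.$$
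The two remaining hypotheses hold along any subsequence for which the Hardy--Littlewood maximal function of $J^j\mathbf 1_{(1/2,1)}$ is bounded at $\tau$. By \eqref{typ}, this maximal function exceeds $A$ only on a set of measure $C\delta^{-2}/A$.

Put $\kappa:=(\Theta/U)^{1/(k-1)}$. Lemma \ref{profile} and \eqref{Uder} now show that $\tau(U^j)'\to\kappa$ in measure on $(\tau_*,1)$. Hence
\begin{equation}\label{ode1}
\tau U'=\kappa\quad\text{a.e. in }(\tau_*,1)\,.
\end{equation}
Consider next
$$\mathcal R_j(\tau):=\int_{B_1\setminus B_{1/2}}|y|^{p_j-N}|\nabla w_{j,\tau}|^{p_j-2}|\partial_\nu w_{j,\tau}|^2\,dy\,.$$
For the profile $\kappa\log|y''|$ and the exponent $k$, this integral equals
$$\kappa^k\int_{B_1\setminus B_{1/2}}\frac{dy}{|y|^{D+2}|y''|^{k-2}}=\kappa^k\sigma\log2\int_{\R^D}\frac{dy'}{(1+|y'|^2)^{(D+2)/2}}=\kappa^k\sigma\omega_D\log2\,.$$
By Fatou's lemma, $(\kappa^k\sigma\omega_D\log2-\mathcal R_j)_+\to0$ in measure. In Lemma \ref{mono} at $x_j$, the error term is $o(1)$. The annulus of radii $\rho_j(\tau)/2$ and $\rho_j(\tau)$ contributes at least $p_j\eps_j\mathcal R_j(\tau)/(\sigma\omega_D)$. Integrating over these annuli with respect to $d\rho/(\rho\log2)=d\tau/(\eps_j\tau\log2)$, we obtain for $\tau_*<s_1<s_2<1$
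$$\Theta(s_2)-\Theta(s_1)\geq k\int_{s_1}^{s_2}\kappa^k\,\frac{d\tau}\tau=k\int_{s_1}^{s_2}\frac{\Theta\,U'}{U}\,d\tau\,.$$
Thus $\Theta/U^k$ is nondecreasing on $(\tau_*,1)$.

\step{Step 5 (conclusion).} This monotonicity and \eqref{ends} give $\Theta_1/U_1^k\leq\theta/\lambda^k$. Combining with \eqref{single}, we get $(\lambda\tau_*/U_1)^{k-1}\leq1+C\delta^2$, that is,
$$\lambda-U_1\leq\lambda(1-\tau_*)+C\delta^2\,.$$
On the other hand, \eqref{single}, \eqref{ends}, and \eqref{lev} show that $\Theta=\theta+O(\sqrt\delta)$ and $U=\lambda+O(\sqrt\delta)$ on $(\tau_*,1)$. So \eqref{ode1} gives
$$\lambda-U_1=(1-\tau_*)\big(\lambda m^{1/(k-1)}+O(\sqrt\delta)\big)\,.$$
As $1-\tau_*\geq\delta$, it follows that $m^{1/(k-1)}\leq1+C\sqrt\delta$. For small $\delta$, this contradicts $m>1$.
\end{proof}

\subsection{Asymptotic of critical pairs}

\begin{proof}[Proof of Theorem \ref{T3}]
Here $N=n$, $D=d$, $b=\eps$, and $v=1/(4\eps^k)$. We may assume that $e_j\wto\mu$, and that $f_j$, $a_j\nabla u_j\otimes\nabla u_j$, and $a_jh_j\nabla u_j$ converge as measures.

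\step{Step 1 (rectifiability).} Locally, $\int(1-u_j)^2\leq C\eps_j^k$. Since $c_j\eps_j^k\to0$, we get $c_j\int(1-u_j)^{p_j}\to0$, and then $\int a_j(1-u_j)^2\to0$ by H\"older's inequality. Use \eqref{out} with a cutoff function $\varphi\geq0$ and $\chi(t)=\min\{\delta t/(1-\delta),1-t\}$. As $0\leq\chi(t)\leq1-t$, we obtain
$$2\int_{\{u_j>1-\delta\}}\varphi e_j\leq\frac\delta{1-\delta}\int\varphi a_j|\nabla u_j|^2+o(1)\leq C\delta+o(1)\,.$$
Let $K\subset\Omega$ be a closed ball with $\mu(\partial K)=0$. For small fixed $r$, $\bar u_j(\cdot,r)\to1$ uniformly on $K$. Corollary \ref{lowcor} with $\ell=\delta/2$ gives $\mu(K)-C\delta\leq\mu(K\cap\{\vartheta>0\})$. Hence $\vartheta>0$ $\mu$-a.e., and $\mu$ is rectifiable by Lemma \ref{limmeas}.

\step{Step 2 (integrality and curvature).} At $\mu$-a.e.\ $x$, Remark \ref{diag} gives a flat sequence of density $\vartheta(x)$ and level $1$. By Proposition \ref{quant}, $\vartheta(x)\in\N$. The limit of $a_j\nabla u_j\otimes\nabla u_j$ has a bounded density with respect to $\mu$. Performing the same blow-up at Lebesgue points of this density, Lemma \ref{flat}(i) identifies it with the projection on the normal space.

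Passing to the limit in \eqref{inn}, we see that the first variation of the varifold is $X\mapsto\lim_j\int a_jh_j\nabla u_j\cdot X$. By the Cauchy--Schwarz inequality, it has the form $-\int H\cdot X\,d\mu$ with $H\in L^2_\loc(\mu)$. For continuous $Y$ one has $f_j\geq-2a_jh_j\nabla u_j\cdot Y-a_j(\nabla u_j\cdot Y)^2$. Therefore
$$\liminf_j\int\varphi f_j\geq\int\varphi\,(2H\cdot Y-|Y|^2)\,d\mu\,.$$
Letting $Y\to H$ in $L^2_\loc(\mu)$ completes the proof.
\end{proof}

\section{Asymptotic of gradient flows}\label{S5}

\subsection{Towards mean curvature flow}

\begin{proof}[Proof of the first part of Theorem \ref{T2}]
Let $\varphi\geq0$ be a $C^2$ test function. Since $|\nabla\varphi|^2\leq C\varphi$, the functions
$$\mathcal B_j(t):=\int\varphi\,a_j|\partial_tu_j|^2+a_j\partial_tu_j\,\nabla u_j\cdot\nabla\varphi\,dx$$
are uniformly bounded from below. For $\varphi$ independent of time, \eqref{locen} thus shows that $t\mapsto\int\varphi e_j(t)-C_\varphi t$ is essentially nonincreasing. By Helly's theorem and a diagonal argument, a subsequence satisfies $e_j(t)\wto\mu_t$ for a.e.\ $t$. We choose $t\mapsto\mu_t$ left continuous on $(0,\infty)$.

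Put $Q_j(t):=\int a_j|\partial_tu_j|^2dx$. By Fatou's lemma, $\liminf_jQ_j(t)<\infty$ for a.e.\ $t$. For such $t$, Theorem \ref{T3} shows that $\mu_t$ is the weight of an integral varifold and that $\int|H|^2d\mu_t\leq\liminf_jQ_j(t)$. In particular, $\iint|H|^2d\mu_t\,dt<\infty$.

Fix $\alpha>0$. Apply Theorem \ref{T3} along a subsequence realizing the lower limit of $\mathcal B_j(t)+\alpha Q_j(t)$. If this lower limit is finite, $Q_j(t)$ is bounded along the subsequence. Since $H$ is determined by $\mu_t$, we get
$$\liminf_j\big(\mathcal B_j(t)+\alpha Q_j(t)\big)\geq\int\big(\varphi|H|^2-H\cdot\nabla\varphi\big)d\mu_t\,.$$
Integrate in time using Fatou's lemma, and let $\alpha\to0$. Then \eqref{locen} gives \eqref{brakke} for a.e.\ $t_1<t_2$, and also for $t_1=0$. Left continuity extends it to all times.
\end{proof}

\subsection{Towards the Steiner and Plateau problems}\label{S52}

\begin{proof}[Proof of the second part of Theorem \ref{T2}]
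{\it Step 1 (initial datum).} Let $V(s)$ be the volume of the $s$-neighborhood of $K_0$. By \cite[3.2.39]{Fe}, $V(s)=(\HH^d(K_0)+o(1))\sigma s^k/k$ as $s\to0$. Since $(1-\eps)p=k-\eps$, an integration by parts gives
$$c\int|\nabla u_0^\eps|^p=c\,\eps^{p-p\eps}\int_0^\eps s^{\eps-k}\,dV(s)=\frac{\eps^{1-p\eps}}\sigma\Big(\eps^{\eps-k}V(\eps)+(k-\eps)\int_0^\eps s^{\eps-k-1}V(s)\,ds\Big)\,.$$
This is finite, and it tends to $\HH^d(K_0)$. The two other terms of the energy tend to $0$, because $1-(s/\eps)^\eps\leq\eps\log(\eps/s)$ and $|\nabla u|^2\leq1+|\nabla u|^p$.

The same computation applies to compact subsets of $K_0$. It shows that $\limsup_\eps e(u_0^\eps)(K)\leq\HH^d(K_0\cap K)$ for every compact $K$. As the total masses converge, $e(u_0^\eps)\wto\HH^d\res K_0$.

\step{Step 2 (proof of {\rm (i)} and {\rm (ii)}).} Fix $\gamma\in\mathscr C$ and $0<r<\dist(\gamma(S),\Gamma)$. Let $N_r$ be the closed $r$-neighborhood of $\gamma(S)$. Using \eqref{slice} in finitely many charts, we have
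$${\rm osc}_S\,g\leq C_S\Big(c\int_S|\nabla g|^p\Big)^{1/p}\,,$$
with $C_S$ independent of $\eps$. For a.e.\ $t$ and a.e.\ $z\in B_r$, the function $g=u_j(\gamma(\cdot)+z,t)$ has a zero. Since $u_j(t)\to1$ in $L^1_\loc$, its mean exceeds $1/2$ for at least half of these $z$ when $j$ is large. Integrating in $z$ gives
\begin{equation}\label{mass}
\mu_t(N_r)\geq c_0(\gamma,r)>0\,.
\end{equation}
By left continuity, this holds for every $t>0$. As $r$ is arbitrary, $\spt\mu_t$ meets $\gamma(S)$.

Let $\overline B_R(x_0)$ be disjoint from $K_0$. Using Brakke's barrier $(R^2-|x-x_0|^2-2dt)_+^3$ in \eqref{brakke}, we see that $\mu_t$ vanishes on $\{|x-x_0|^2<R^2-2dt\}$. Letting these balls exhaust a half-space proves the convex hull property.

Finally, choose $t_i\to\infty$ such that $\mu_{t_i}$ is integral and $\int|H|^2d\mu_{t_i}\to0$. By Allard's compactness theorem \cite{Al72}, a subsequence converges to a stationary integral varifold in $\R^n\setminus\Gamma$. Inequality \eqref{mass} passes to the limit, so its support is spanning.

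\step{Step 3 (proof of {\rm (iii)}).} Let $\mu$ be either $\mu_t$ or the limit in (ii). Suppose that two points of $\Gamma$ lie in different components of the compact set $\Gamma\cup\spt\mu$. Then they are separated by a closed connected smooth hypersurface $S$ which is disjoint from this set. Every map homotopic in $\R^n\setminus\Gamma$ to the inclusion of $S$ has different winding numbers modulo $2$ around the two points. It must therefore meet the connected set $K_0$. So the inclusion of $S$ belongs to $\mathscr C$, in contradiction with the spanning property.
\end{proof}

\end{document}
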